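\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mat}{Mat}

\title{Centers of Crystallographic Hecke Algebras\\ and Generalized Double Affine Hecke Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Hecke algebra of a complex crystallographic group deforms a twisted group algebra. We show that when the twist has finite order every central element survives the deformation, after correction by terms of lower degree. This determines, for all such groups and all parameters, when the Hecke algebra is finite over its center and what its PI degree is. For the generalized double affine Hecke algebras of types $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$ and arbitrary rank, this proves conjectures of Etingof, Gan, and Oblomkov. We also prove their conjecture that for $q=1$ and otherwise generic parameters these algebras are Azumaya algebras over character varieties of a punctured sphere.
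\end{abstract}

\section{Introduction}

A complex crystallographic group $G$ is an extension of a finite unitary group $W$ by a lattice $\Lambda$, so $\C G$ is a crossed product of a Laurent polynomial ring with $W$. Replacing the order relations of the reflections by polynomial relations in the braid group deforms $\C G$ to a Hecke algebra~\cite{Et}. Weyl groups lead to double affine Hecke algebras, whose centers can be studied through a polynomial representation and two large commutative subalgebras~\cite{Ob}. For other groups these tools are missing.

The main other examples are the generalized double affine Hecke algebras $H_n(u,t)$ of Etingof, Gan, and Oblomkov~\cite{EGO}, attached to the diagrams $\widetilde D_4$, $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$. In~\cite[Section~5]{EGO} it is conjectured that they behave like their rational degenerations, which come from symplectic reflection algebras~\cite{EG}. They should be finite over their centers when a certain monomial $q$ in the parameters is a root of unity. For $q=1$ their simple modules should generically be classified by a character variety. The case $n=1$ is due to Etingof, Oblomkov, and Rains~\cite{EOR}. Type $\widetilde D_4$ gives Sahi's algebra, and there the conjecture on character varieties was proved by Chalykh and Ryan~\cite{CR}. To our knowledge the three exceptional types have remained open for $n\ge2$.

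Our approach has a parallel in the degree-one rational Cherednik algebras of Foster-Greenwood and Kriloff~\cite{FGK}, built on the PBW conditions of~\cite{SW}. There an obstruction to deforming a skew group algebra is sorted by its degree and by its support in the group. It need not vanish, provided a new term of lower degree cancels it: linear terms on transpositions are repaired by constant terms on $3$-cycles. A similar pattern appears in the problem of lifting central elements. On the identity the obstruction vanishes for reasons of degree. Off the identity it is cancelled by terms of lower degree.

In the first theorem $Q$ is an alternating bicharacter of $\Lambda$ that depends only on the constant terms of the Hecke relations, and $\Lambda_Q$ is its radical (Section~\ref{sec:basis}).

\begin{Theorem}\label{thA}
Let $G$ be a complex crystallographic group acting on $\C^n$, and let $\cH_c$ be its Hecke algebra at any complex parameters. Then $\cH_c$ has Gelfand--Kirillov dimension $2n$, and the following are equivalent:
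\begin{enumerate}\itemsep=0pt
\item[$(1)$] $\Lambda_Q$ has finite index in $\Lambda$,
\item[$(2)$] $\cH_c$ is a finitely generated module over its center,
\item[$(3)$] $\cH_c$ satisfies a polynomial identity.
\end{enumerate}
When they hold, $\cH_c$ is Noetherian of PI degree $|W|\,[\Lambda:\Lambda_Q]^{1/2}$. Its center is then reduced and finitely generated, and is a flat deformation of the center of a twisted group algebra of $G$.
\end{Theorem}

In the second theorem $\ell=2,3,4,6$ in types $\widetilde D_4$, $\widetilde E_6$, $\widetilde E_7$, $\widetilde E_8$ respectively. The idempotent $e$, the character variety $\cX_{u,t}$, and the map $\Phi$ are those of~\cite{EGO} and are recalled in Section~\ref{sec:gdaha}.

\begin{Theorem}\label{thB}
Let $n\ge2$, let $H=H_n(u,t)$ be of one of these four types, and let $Z$ be its center.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] For all parameters, $H$ has Gelfand--Kirillov dimension $2n$. It is a PI algebra if and only if $q$ is a root of unity. If $q$ has order $k$, then $H$ is a finite $Z$-module of PI degree $n!(k\ell)^n$.
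\item[$(2)$] Suppose $q=1$ and $(u,t)$ is otherwise generic. Then $z\mapsto ze$ is an isomorphism $Z\to eHe$, and $\Phi\colon\Spec Z\to\cX_{u,t}$ is an isomorphism onto a smooth irreducible variety of dimension $2n$. The algebra $H\cong\End_Z(He)$ is Azumaya, and each simple module restricts to the regular representation of the Ariki--Koike algebra.
\end{enumerate}
\end{Theorem}

Here generic means outside a countable union of proper subvarieties. One also expects $H$ to be generically Azumaya at roots of unity $q\ne1$. We do not prove this.

After the preliminaries in Section~\ref{sec:prelim}, Section~\ref{sec:segments} supplies our main tool, a notion of degree for which leading terms can be computed. Filtering by length follows the rank one theory~\cite{EOR}, and shortening paths in the complement of the mirrors has precedents in~\cite{AB,HKTY}. The obstructions are cleared in Section~\ref{sec:obstr}. Theorems~\ref{thA} and~\ref{thB} are proved in Sections~\ref{sec:finite} and~\ref{sec:gdaha}.

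\section{Preliminaries}\label{sec:prelim}

\subsection{Crystallographic groups}
Let $G$ be a discrete cocompact group of affine unitary transformations of $V=\C^n$. Its translations form a lattice $\Lambda$ of rank $2n$, and the linear parts $\bar g$ form a finite group $W\cong G/\Lambda$. A \emph{mirror} is an affine hyperplane $M$ with nontrivial pointwise stabilizer. This stabilizer is cyclic of some order $d_M$, generated by the rotation $s_M$ through $2\pi/d_M$.

Let $V^\circ$ be the set of points with trivial stabilizer. Let $Y$ be the set of points whose stabilizer is neither trivial nor of the form $\langle s_M\rangle$. It is a locally finite union of affine subspaces of real codimension at least four.

\subsection{Hecke algebras}
Fix numbers $a_M\in\C^\times$, and let $R$ be the polynomial ring over $\C$ in variables $c_{M,j}$, $0<j<d_M$. Both depend only on the $G$-orbit of $M$. Let $\sigma_M$ denote a small positive loop in $V^\circ/G$ around the image of $M$. The Hecke relations are
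\begin{equation}\label{eq:hecke}
\sigma_M^{d_M}=a_M+\sum_{0<j<d_M}c_{M,j}\,\sigma_M^j .
\end{equation}
For a commutative $R$-algebra $A$ and $p,p'\in V^\circ$, let $\cH_A(p,p')$ be the free $A$-module on homotopy classes of paths in $V^\circ/G$ from $Gp$ to $Gp'$, modulo the relations~\eqref{eq:hecke} inserted anywhere along a path. Paths multiply by concatenation from left to right. We draw them in $V^\circ$, as polygonal paths from $p$ to a point of $Gp'$.

The \emph{Hecke algebra} is $\cH_A=\cH_A(p,p)$. We write $\cH_c$ when the variables take complex values $c$, and $\cH_0$ when $c=0$.

The next result is Etingof's flatness theorem for a finite group acting on a complex manifold with $\pi_2\otimes\mathbb{Q}=0$, applied to $V/\Lambda$.

\begin{Theorem}[{\cite[Section~3]{Et}}]\label{th:Et}
Take the Hecke relations $\prod_{j=1}^{d_M}\big(\sigma_M-\exp(2\pi i j/d_M+\eta_{M,j})\big)=0$ with formal variables $\eta_{M,j}$. The $\eta$-adically completed Hecke algebra is a flat formal deformation of $\C G$.
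\end{Theorem}

\subsection{Norms and chambers}
All norms on the real vector space $V$ are assumed $W$-invariant. A norm is \emph{strict} if $\|x+wx\|<2\|x\|$ whenever $w\in W$ and $wx\ne x$. Adding any norm to a strict one gives a strict one. A norm is \emph{polyhedral} if $\|x\|=\sum_i|\phi_i(x)|$ for finitely many nonzero real linear forms $\phi_i$ that are integral on $\Lambda$.

\begin{Lemma}
Strict polyhedral norms exist.
\end{Lemma}

\begin{proof}
Let $w\ne1$ and let $x$ be a unit vector orthogonal to $V^w$. Then $wx$ is not a positive multiple of $x$. Since $V^w$ is a rational subspace, some integral form $\phi$ vanishing on $V^w$ has $\phi(x)>0>\phi(wx)$. By compactness finitely many such forms serve for all $w$ and $x$. Adjoin a basis of integral forms and all $W$-translates.
\end{proof}

The \emph{chambers} of a polyhedral norm are the components $C$ of the complement of $\bigcup_i\ker\phi_i$. On $\overline C$ the norm equals a linear form $\xi_C$, and off $\overline C$ it is larger than $\xi_C$. We have $\|x+y\|=\|x\|+\|y\|$ exactly when $x$ and $y$ lie in a common closed chamber. So for a strict polyhedral norm, \emph{a closed chamber meets each $W$-orbit at most once}. In particular $W$ permutes the chambers freely, and $\xi_C\circ w\ne\xi_C$ for $w\ne1$.

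The length $|\gamma|$ of a path is the sum of the norms of its edges. Let $F_{<r}$ be the span of the paths of length less than $r$, and put $F_{\le r}=\bigcap_{r'>r}F_{<r'}$. These filtrations are compatible with multiplication.

\subsection{Strategy}
Length will play the role that polynomial degree plays in~\cite{FGK}. The terms of~\eqref{eq:hecke} involving $c$ lower the length, so leading terms multiply as they do in $\cH_0$. We then lift the center of $\cH_0$ order by order in $c$. At each order the obstruction defines a bracket on that center, a device due to Hayashi~\cite{Ha} and used for symplectic reflection algebras in~\cite{EG}. We show that the bracket vanishes, that the rest of the obstruction can be cancelled, and that the corrections have lower degree. This last point turns formal solutions into algebraic ones.

\section{Segments and leading terms}\label{sec:segments}

\subsection{Crossing a mirror}
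Call $x\in V^\circ$ \emph{clear} (from $p$) if the segment $[p,x]$ misses $Y$. The segment then meets the mirrors in finitely many points, each lying on just one mirror.

Let $h\in M$ be such a point and put $v=x-p$. For small $\varepsilon$ and $0\le j\le d_M$, let $\mu_j$ be a path near $h$ from $h-\varepsilon v$ to $h+\varepsilon\bar s_M^{\,j}v$ along which the argument of the coordinate normal to $M$ changes by $-\pi+2\pi j/d_M$. In $V^\circ/G$ we have $\mu_j=\mu_0\sigma_M^j$, so
\begin{equation}\label{eq:flip}
\mu_{d_M}=a_M\mu_0+\sum_{0<j<d_M}c_{M,j}\,\mu_j .
\end{equation}
A \emph{resolution} of $[p,x]$ is obtained by replacing each crossing by $\mu_0$ or $\mu_{d_M}$. Its class has representatives of length arbitrarily close to $\|x-p\|$.

\begin{Lemma}\label{le:flip}
Let $x$ be clear.
\begin{enumerate}\itemsep=0pt
\item[$(1)$] For a strict norm, any two resolutions $b,b'$ of $[p,x]$ satisfy $b'-\epsilon b\in F_{<\|x-p\|}$. Here $\epsilon$ is a product of numbers $a_M^{\pm1}$, and $b'=\epsilon b$ when $c=0$.
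\item[$(2)$] Every $x'$ near $x$ is clear, and a resolution of $[p,x']$ followed by $[x',x]$ is homotopic to a resolution of $[p,x]$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(1) Change one crossing at a time, using~\eqref{eq:flip}. For $0<j<d_M$ we may take $\mu_j$ to be the straight chord. Since $v$ is not parallel to $M$, its length $\varepsilon\|v+\bar s_M^{\,j}v\|$ is less than $2\varepsilon\|v\|$. Making the other detours small enough gives a path of total length less than $\|x-p\|$.

(2) The segment $[p,x']$ is uniformly close to $[p,x]$, so it can leave $V^\circ$ only near the crossing points. Near each of them its normal coordinate runs along a segment with almost opposite endpoints. After resolving, the argument therefore changes by almost $\pi$ or almost $-\pi$.
\end{proof}

\subsection{A basis adapted to every norm}\label{sec:basis}

\begin{Theorem}\label{th:basis}
Suppose every $x\in Gp'$ is clear, and choose a resolution $b_x$ of each $[p,x]$. The $b_x$ form a basis of $\cH_A(p,p')$. For every norm, those with $\|x-p\|<r$ span $F_{<r}$.
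\end{Theorem}

\begin{proof}
\emph{Spanning.} First let the norm be strict. Call a point \emph{good} if its whole orbit is clear. We argue for all good $p'$, all $r$, and all choices at once, by induction on a bound $k$ for the number of $x\in Gp'$ with $\|x-p\|<r$. If $k=0$ there is no path of length less than $r$.

For good $y$, let $S(y,\theta)$ be the span of all resolutions of all $[p,x]$ with $x\in Gy$ and $\|x-p\|\le\theta$. We first observe:
\begin{quote}
$(*)$ If there are at most $k$ such $x$, then any choice of one resolution for each $x$ spans $S(y,\theta)$.
\end{quote}
Indeed, fewer than $k$ points of $Gy$ are closer to $p$ than $x$ is. So the induction hypothesis applies to the remainder in Lemma~\ref{le:flip}(1).

Now let $\gamma\colon[0,l]\to V^\circ$ be a path from $p$ to $Gp'$, parametrized by length, with $l<r$. The points that are not good lie in countably many affine subspaces of real codimension at least three. After subdividing and moving the interior vertices slightly, we may assume $\gamma(\theta)$ is good for $\theta>0$. By the triangle inequality the sets
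\[
G_\theta=\{g\in G:\|g\gamma(\theta)-p\|\le\theta\}
\]
increase with $\theta$, so each has at most $k$ elements. Put $S_\theta=S(\gamma(\theta),\theta)$. We claim that $\gamma|_{[0,\theta]}\in S_\theta$ for all $\theta>0$. This is clear for small $\theta$.

Fix $\theta_0>0$ and let $\theta$ be close to it. If $\theta<\theta_0$, then appending $\gamma|_{[\theta,\theta_0]}$ maps $S_\theta$ into $S_{\theta_0}$ by Lemma~\ref{le:flip}(2). If $\theta>\theta_0$, choose a resolution of $[p,g\gamma(\theta)]$ for each $g\in G_{\theta_0}$. Carried back to $\theta_0$, these span $S_{\theta_0}$ by Lemma~\ref{le:flip}(2) and $(*)$. So appending $\gamma|_{[\theta_0,\theta]}$ maps $S_{\theta_0}$ into $S_\theta$. The claim thus passes to increasing limits and to points slightly further on, and so holds at $\theta=l$. Now $(*)$ completes the induction.

For an arbitrary norm, add a small multiple of a strict norm. A given path of length less than $r$ still has length less than $r$, and we apply the strict case.

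\emph{Independence.} The argument above works equally when the $a_M$ are invertible indeterminates. The ring $\C[a_M^{\pm1},c_{M,j}]$ embeds in $\C[[\eta]]$ as in Theorem~\ref{th:Et}. After multiplication by a fixed path from $p'$ to $p$, the $b_x$ become loops lifting distinct elements of $G$. By flatness they are independent over $\C[[\eta]]$. So they form a basis over $\C[a_M^{\pm1},c_{M,j}]$, and hence after any base change.
\end{proof}

At $c=0$ the relations are homogeneous for the grading by $G$. So $\cH_0$ is a twisted group algebra of $G$. For $p$ in general position the segments $\tau_\lambda=[p,p+\lambda]$, $\lambda\in\Lambda$, lie in $V^\circ$. The equation
\[
\tau_\lambda\tau_\mu=Q(\lambda,\mu)\,\tau_\mu\tau_\lambda\qquad\text{in }\cH_0
\]
defines a $W$-invariant alternating bicharacter $Q$ of $\Lambda$. Let $\Lambda_Q$ be its radical.

\subsection{Loops and products}
From now on we choose $p$, and then $p'$, so that the following hold for all strict polyhedral norms, all $x\in Gp'$, and all $\lambda\in\Lambda$.
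\begin{enumerate}\itemsep=0pt
\item[(a)] We have $[p,p+\lambda]\subset V^\circ$, triangles with vertices in $p+\Lambda$ miss $Y$, and $\|gp-p\|\notin\Z$ for $g\notin\Lambda$. The same holds for $p'$.
\item[(b)] We have $[p,x]\subset V^\circ$, the vector $x-p$ lies in an open chamber, and the triangles $(p,p+\lambda,x)$ and $(p,x,x+\lambda)$ miss $Y$.
\end{enumerate}
These conditions exclude only countably many proper real affine subspaces. For $\|gp-p\|\notin\Z$ this uses $\xi_C\circ\bar g\ne\xi_C$. Now $b_x=[p,x]$, and we put $\tau'_\lambda=[p',p'+\lambda]$.

\begin{Lemma}\label{le:loops}
Fix any norm and $r>0$. If $p'$ is close enough to $p$ and $\delta=[p,p']$, then the loops $b_{gp'}\delta^{-1}$ with $\|gp-p\|<r$ form a basis of $F_{<r}\subset\cH_A$. In particular $F_{<r}$ is a free direct summand whose formation commutes with base change.
\end{Lemma}

\begin{proof}
Let $r^-$ be the largest value of $\|gp-p\|$ below $r$. Suppose $\rho=\|p'-p\|$ satisfies $4\rho<r-r^-$. The listed loops have length at most $r^-+2\rho<r-2\rho$. Theorem~\ref{th:basis}, applied to $\gamma\delta$, shows that their span contains each loop $\gamma$ of length less than $r-2\rho$. So their span is $F_{<r-2\rho}$. Using points $p'$ still closer to $p$, we see that this module does not grow as $\rho\to0$. Hence it equals $F_{<r}$.
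\end{proof}

For a strict polyhedral norm and an integer $r\geq0$, condition (a) then gives
\begin{equation}\label{eq:top}
F_{\le r}=F_{<r}\oplus\bigoplus_{\|\lambda\|=r}A\tau_\lambda .
\end{equation}

\begin{Corollary}\label{co:GK}
The algebra $\cH_A$ is finitely generated, and $\cH_c$ has Gelfand--Kirillov dimension $2n$.
\end{Corollary}

\begin{proof}
Choose $\kappa$ so that each point of $V^\circ$ is joined to $Gp$ by a path in $V^\circ$ of length less than $\kappa$. For an integer $r>0$, cut a loop of length less than $r$ into $r$ equal pieces, and return to $Gp$ after each piece. This gives $F_{<r}\subseteq(F_{<2\kappa+1})^r\subseteq F_{<(2\kappa+1)r}$. By Lemma~\ref{le:loops} the rank of $F_{<r}$ grows like $r^{2n}$.
\end{proof}

\begin{Lemma}\label{le:product}
Let the norm be strict and polyhedral. Let $\gamma=[p,y][y,x]$, where the triangle $(p,y,x)$ misses $Y$ and its sides lie in $V^\circ$. If $\gamma=\epsilon\,[p,x]$ at $c=0$, then for all $A$,
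\[
\gamma\equiv\epsilon\,[p,x]\pmod{F_{<|\gamma|}}.
\]
The right side lies in $F_{<|\gamma|}$ unless both edges of $\gamma$ point into a common closed chamber.
\end{Lemma}

\begin{proof}
For $y'\in[y,x]$, consider a resolution of $[p,y']$ followed by $[y',x]$. We have $\|y'-p\|+\|x-y'\|\le|\gamma|$. By Lemma~\ref{le:flip}, the class of this path modulo $F_{<|\gamma|}$ changes only by factors $a_M^{\pm1}$ when the resolution changes or $y'$ moves slightly. The same factors occur at $c=0$. Now move $y'$ from $y$ to $x$.
\end{proof}

By (a) and (b) this applies to $\tau_\lambda\tau_\mu$, to $\tau_\lambda b_x$, and to $b_x\tau'_\lambda$. For $x=gp'$ the last two end at $x+\lambda$ and $x+\bar g\lambda$.

\section{Clearing obstructions to lifting the center}\label{sec:obstr}

Fix a strict polyhedral norm. Let $L\subset\cH_0$ be the span of all $\tau_\lambda$, and let $L_Q$ be the span of those with $\lambda\in\Lambda_Q$. Then $L$ is a domain, and its center $L_Q$ is a Laurent polynomial ring. Elements of $G\setminus\Lambda$ have infinite conjugacy classes, so the center of $\cH_0$ is $Z_0=L_Q^W$. It has a basis
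\[
z_O=\sum_{\mu\in O}\alpha_\mu\tau_\mu,\qquad\alpha_\mu\in\C^\times,
\]
where $O$ runs over a set $\mathcal{O}$ of $W$-orbits in $\Lambda_Q$. This set contains every free orbit. It also contains every orbit in $|W|\Lambda_Q$, because the stabilizer of $\mu\in\Lambda_Q$ in $W$ acts on $\tau_\mu$ by a character. We write $z_O$ for the same combination of paths in any $\cH_A$, and $\|O\|$ for the norm of the elements of $O$.

\subsection{Leading parts of central elements}

\begin{Proposition}\label{pr:lead}
Let $z\ne0$ be central in $\cH_A$. There are an integer $r$ and a nonzero $A$-linear combination $\bar z$ of the $z_O$ with $\|O\|=r$ such that $z-\bar z\in F_{<r}$.
\end{Proposition}

We call $r$ the degree of $z$ and $\bar z$ its leading part.

\begin{proof}
\emph{Step 1: the leading terms are translations.} By Lemma~\ref{le:loops} there is a least $r$ with $z\in F_{\le r}$. In each chamber $C$ choose $\lambda_C\in\Lambda$ with $\|\lambda_C-w\lambda_C\|>2r+2$ for all $w\ne1$. Take $p'$ so close to $p$ that $\tau_\lambda\delta=\delta\tau'_\lambda$ for all $\lambda=\lambda_C$, and expand $z\delta$ in the basis $b_x$. Among the points that occur, let $x=gp'$ maximize $\|x-p\|$. For $p'$ close enough to $p$ we have $\|gp-p\|=r$ and $\|x-p\|\le r+1$.

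Let $C$ contain $x-p$ and put $\lambda=\lambda_C$. Centrality gives $\tau_\lambda\,z\delta=z\delta\,\tau'_\lambda$. By Lemma~\ref{le:product}, $b_{x+\lambda}$ occurs on the left, in the top degree $\|x-p\|+\|\lambda\|$. It must then occur on the right, so $x+\lambda=g'(p'+\lambda)$ for some $g'p'$ occurring in $z\delta$. As $G$ acts freely on $V^\circ$, this forces $\bar g'=\bar g$. Therefore
\[
\|\lambda-\bar g\lambda\|=\|g'p'-x\|\le2r+2,
\]
and $\bar g=1$. So $r$ is an integer. By~\eqref{eq:top}, $z\equiv\bar z=\sum_{\|\mu\|=r}\beta_\mu\tau_\mu$ modulo $F_{<r}$, with $\bar z\ne0$.

\emph{Step 2: $\bar z$ is central in $A\otimes\cH_0$.} Let $z'$ be the central element of $\cH_A(p',p')$ with $zy=yz'$ for all $y\in\cH_A(p,p')$. By Step~1 it has an integer degree $r'$ and leading part $\sum\beta'_\nu\tau'_\nu$.

For $x=gp'$ with $x-p\in C$, apply Lemma~\ref{le:product} to both sides of $zb_x=b_xz'$. Choosing $x$ so that the top degree part of one side is nonzero shows that $r=r'$. Comparing top degree parts then gives
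\begin{equation}\label{eq:conj}
\beta_\mu\tau_\mu\,b_x=b_x\,\beta'_\nu\tau'_\nu\quad\text{at }c=0,\qquad\text{whenever }\mu=\bar g\nu\in\overline C .
\end{equation}
Given $h\in G$ and $\mu$, choose $C$ with $\mu\in\overline C$. Choose $x$ so far inside $p+C$ that $hx-p\in\bar hC$. Equation~\eqref{eq:conj} holds for $(x,\mu)$ and for $(hx,\bar h\mu)$ with the same $\nu$. Hence $b_{hx}b_x^{-1}$, which spans the $h$-component of $\cH_0$, conjugates $\beta_\mu\tau_\mu$ to $\beta_{\bar h\mu}\tau_{\bar h\mu}$. So $\bar z$ is central.
\end{proof}

\subsection{Obstructions on and off the identity}
For the rest of this section assume that $\Lambda_Q$ has finite index, and put
\[
d=|W|\,[\Lambda:\Lambda_Q]^{1/2},\qquad T=\Spec L_Q .
\]
Since $W$ acts complex linearly on $V$, the map $w-1$ has real rank at least two for $w\neq1$. So the fixed locus of $w$ in $T$ has codimension at least two.

Let $U\subset T/W=\Spec Z_0$ be the image of the locus where $W$ acts freely. \emph{Over $U$ the algebra $\cH_0$ is Azumaya of degree $d$.} Indeed it is locally free there. The fibers of $L$ over $T$ are matrix algebras of size $[\Lambda:\Lambda_Q]^{1/2}$. A fiber of $\cH_0$ over $U$ is a crossed product of $W$ with $|W|$ of these, which $W$ permutes simply transitively.

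\begin{Lemma}[on the identity]\label{le:on}
Let $\{\,,\}$ be a skew-symmetric biderivation of $Z_0$ such that $\{z_O,z_{O'}\}\in F_{<\|O\|+\|O'\|}$ for all $O,O'\in\mathcal{O}$. Then $\{\,,\}=0$.
\end{Lemma}

\begin{proof}
The biderivation is a bivector field on $U$. It lifts to the free locus in $T$ and extends across the complement, which has codimension at least two. Thus
\[
\{\tau_\lambda,\tau_\mu\}=\sum_{\nu\in S}\pi_\nu(\lambda,\mu)\,\tau_\nu\tau_\lambda\tau_\mu
\]
for a finite set $S\subset\Lambda_Q$ and nonzero bilinear forms $\pi_\nu$ on $\Lambda_Q$.

Suppose $\nu\in S$. Choose a chamber $C$ with $\nu\in\overline C$, and $\lambda,\mu\in C\cap\Lambda_Q$ with $\pi_\nu(\lambda,\mu)\ne0$. After replacing $\lambda$ and $\mu$ by large multiples, we have
\[
\xi_C(w\lambda+w'\mu+\nu')<\xi_C(\lambda+\mu+\nu)\qquad\text{for all }(w,w')\ne(1,1),\ \nu'\in S.
\]
So $\tau_{\lambda+\mu+\nu}$ occurs in $\{z_{W\lambda},z_{W\mu}\}$. But $\|\lambda+\mu+\nu\|=\|\lambda\|+\|\mu\|+\|\nu\|$, which contradicts the hypothesis. Hence $S$ is empty.
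\end{proof}

\begin{Lemma}[off the identity]\label{le:off}
A derivation of $\cH_0$ that vanishes on $Z_0$ is inner.
\end{Lemma}

\begin{proof}
The derivation is $Z_0$-linear. On the Azumaya locus $U$ it is therefore $[y,\cdot\,]$ for a unique section $y$ of reduced trace zero. Now $\cH_0$ is a free $L_Q$-module, and the preimage of $U$ in $T$ has complement of codimension at least two. So $y$ extends to an element of $\cH_0$.
\end{proof}

\subsection{Lifting the center}

\begin{Theorem}\label{th:lift}
For each $O\in\mathcal{O}$ there is a central element $\tilde z_O\in z_O+F_{<\|O\|}$ of $\cH_R$ that specializes to $z_O$ at $c=0$. For every $A$, these elements form a basis of the center of $\cH_A$.
\end{Theorem}

\begin{proof}
Fix complex values $c$ and first work over $\C[\hbar]$ with parameters $\hbar c$. Suppose that for every $O$ we have an element $z^{(k)}_O\in z_O+\hbar F_{<\|O\|}$ that is central modulo $\hbar^k$. For $k=1$ we take $z_O$. Extend $z_O\mapsto z_O^{(k)}$ linearly to $Z_0$. For $z\in Z_0$, the obstruction to going further is the derivation
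\[
D_z(h)=\hbar^{-k}\big[z^{(k)},h\big]\bmod\hbar
\]
of $\cH_0$.

\emph{The obstruction vanishes on $Z_0$.} Derivations preserve the center, so $\{z,z'\}=D_z(z')$ lies in $Z_0$. It equals $\hbar^{-k}[z^{(k)},z'^{(k)}]$ modulo $\hbar$. Hence it is skew-symmetric, and so a biderivation. The elements $z_O$ and $z_{O'}$ commute in $\cH_0$, so Lemma~\ref{le:product} gives
\[
\big[z_O^{(k)},z_{O'}^{(k)}\big]\in F_{<\|O\|+\|O'\|}.
\]
This submodule is a direct summand, so we may divide by $\hbar^k$. Lemma~\ref{le:on} now shows that the bracket is zero.

\emph{The obstruction is cancelled.} By Lemma~\ref{le:off}, $D_{z_O}=[y,\cdot\,]$ for some $y$. Then $z^*=z_O^{(k)}-\hbar^ky$ is central modulo $\hbar^{k+1}$.

\emph{The correction can be taken of lower degree.} Apply Proposition~\ref{pr:lead} to $z^*$ over $\C[\hbar]/(\hbar^{k+1})$. If its degree exceeds $\|O\|$, then its leading part lies in $\hbar^kZ_0$. Such an element is central modulo $\hbar^{k+1}$, and subtracting it lowers the degree. After finitely many steps the degree is $\|O\|$ and the leading part lies in $z_O+\hbar^kZ_0$. One more subtraction gives $z_O^{(k+1)}$, congruent to $z_O^{(k)}$ modulo $\hbar^k$.

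\emph{Algebraization.} The module $F_{\le\|O\|}$ has finite rank, so the $z_O^{(k)}$ converge to a central element of $\cH_{\C[[\hbar]]}$ with leading part $z_O$. For an integer $r$, let $n_r$ be the number of $O\in\mathcal{O}$ with $\|O\|\le r$. Commutators with a finite set of generators define a matrix over $R$, whose kernel at any parameter value is the space of central elements in $F_{\le r}$. Over $\C((\hbar))$ this kernel has dimension at least $n_r$. So the same holds at $\hbar=1$, that is, at $c$. By Proposition~\ref{pr:lead} the dimension is also at most $n_r$.

The matrix therefore has constant rank on $\Spec R$, and its kernel is a subbundle. Taking leading parts maps this subbundle to $\bigoplus_{\|O\|=r}Rz_O$. By the dimension count this map is onto at every point, hence onto. This produces the $\tilde z_O$. Subtracting constant multiples of those of lower degree makes them specialize to $z_O$. They form a basis of the center by Proposition~\ref{pr:lead} and induction on degree.
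\end{proof}

\section{Finiteness over the center}\label{sec:finite}

\begin{Proposition}\label{pr:finite}
Suppose $\Lambda_Q$ has finite index. Then $\cH_R$ is a finite module over a finitely generated central subalgebra, and it satisfies the identities of $d\times d$ matrices. The center of each $\cH_c$ is reduced.
\end{Proposition}

\begin{proof}
For each chamber $C$ choose finitely many nonzero vectors $\lambda_i\in|W|\Lambda_Q$ that generate the cone $\overline C$. Let $x\in Gp'$ with $x-p\in C$. Then $x-p$ is a combination of the $\lambda_i$ with positive coefficients. If $\|x-p\|$ is large, some coefficient exceeds $1$, and then $x-\lambda_i-p\in C$.

The orbit $W\lambda_i$ meets $\overline C$ only in $\lambda_i$. So Lemma~\ref{le:product} gives
\[
\tilde z_{W\lambda_i}\,b_{x-\lambda_i}\in\C^\times b_x+F_{<\|x-p\|}.
\]
By induction on $\|x-p\|$, finitely many $b_x$ generate $\cH_R(p,p')\cong\cH_R$ over the $R$-algebra generated by the $\tilde z_{W\lambda_i}$. In particular the center $Z_R$ is finitely generated.

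Let $\mathfrak n$ be a maximal ideal of $Z_R$ belonging to a point of $U$ at $c=0$. Both $\cH_R$ and $Z_R$ are free over $R$. By the fiberwise criterion for flatness, $(\cH_R)_{\mathfrak n}$ is free over $(Z_R)_{\mathfrak n}$. Its closed fiber is $\Mat_d(\C)$, so it is Azumaya of degree $d$.

Each $f\in Z_R\setminus\mathfrak n$ has nonzero image in $Z_0$, and $\cH_0$ is torsion-free over $Z_0$. Considering terms of lowest order in $c$ shows that $f$ is not a zero divisor in $\cH_R$. Hence $\cH_R$ embeds in $(\cH_R)_{\mathfrak n}$ and satisfies the identities of $d\times d$ matrices.

Finally let $z\ne0$ be central in $\cH_c$. Choose $C$ so that the part $\bar z_C$ of $\bar z$ supported in $\overline C$ is nonzero, and take $x$ with $x-p\in C$. By Lemma~\ref{le:product}, the top degree part of $z^kb_x$ is $\bar z_C^{\,k}b_x$, computed at $c=0$. This is nonzero because $L$ is a domain.
\end{proof}

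\begin{proof}[Proof of Theorem~\ref{thA}]
The growth is given by Corollary~\ref{co:GK}. Proposition~\ref{pr:finite} shows that (1) implies (2), and (2) clearly implies (3). In view of that proposition and Theorem~\ref{th:lift}, it remains to show that (3) implies (1) and that the PI degree is at least $d$.

Write $\gr=\bigoplus_rF_{\le r}/F_{<r}$. Multilinear identities of $\cH_c$ pass to $\gr\cH_c$. Fix a chamber $C$, and let $L_C$ be the span at $c=0$ of the $\tau'_\lambda$ with $\lambda\in\overline C$. By~\eqref{eq:top} and Lemma~\ref{le:product}, $L_C$ is a subalgebra of $\gr\cH_c(p',p')$. The quantum torus $L$ is an Ore localization of $L_C$, and it is PI only if $\Lambda_Q$ has finite index. So (3) implies (1).

Now assume (1). For each $w\in W$ choose $g_w\in G$ with linear part $w$ and $g_wp'-p\in wC$. Choose $\lambda\in C\cap\Lambda_Q$ so large that $g_w^{-1}p+\lambda-p'\in C$ for all $w$. Put
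\[
\mathbf u_w=[p,g_wp'],\qquad \mathbf v_w=[p',g_w^{-1}p+\lambda].
\]
The two edges of $\mathbf v_w\mathbf u_{w'}$ point into $C$ and $w^{-1}w'C$. If $w\ne w'$, cutting the corner shortens the path. If $w=w'$, Lemma~\ref{le:product} applies with base point $p'$. So after rescaling the $\mathbf v_w$, the column $\mathbf v$ and the row $\mathbf u$ satisfy $\mathbf v\mathbf u=\tau'_\lambda I$ in $\gr$. The element $\tau'_\lambda$ is central in $L_C$.

Let $f$ be a multilinear identity of $\cH_c$ of degree $k$. For $Y_i\in\Mat_{|W|}(L_C)$ we get
\[
0=\mathbf v\,f(\mathbf uY_1\mathbf v,\dots,\mathbf uY_k\mathbf v)\,\mathbf u=(\tau'_\lambda)^{k+1}f(Y_1,\dots,Y_k).
\]
Thus $f$ is an identity of $\Mat_{|W|}(L_C)$, which has PI degree $d$.
\end{proof}

\section{Generalized double affine Hecke algebras}\label{sec:gdaha}

\subsection{The algebras}
Let $(d_1,\dots,d_m)$ be $(2,2,2,2)$, $(3,3,3)$, $(2,4,4)$, or $(2,3,6)$, and put $\ell=d_m$. The $n$-strand braid group of the sphere with $m$ punctures is generated by half twists $T_1,\dots,T_{n-1}$ and loops $U_1,\dots,U_m$ of the first point around the punctures. The algebra $H_n(u,t)$ of~\cite{EGO} is the quotient of its group algebra by
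\[
\prod_{j=1}^{d_k}(U_k-u_{kj})=0,\qquad T_i-T_i^{-1}=t-t^{-1}.
\]
Its quantum parameter is $q=\prod_{k,j}u_{kj}^{-\ell/d_k}$.

Let $\Lambda_1$ be the Gaussian integers if $\ell=2,4$, and the Eisenstein integers if $\ell=3,6$. Then $H_n(u,t)$ is the Hecke algebra of $G=\Lambda_1^n\rtimes W$, where $W=(\Z/\ell)^n\rtimes S_n$~\cite[Section~3.4]{EGO}. We let $0\in\C$ lie over the $m$th puncture. The constant terms in~\eqref{eq:hecke} are $a_k=(-1)^{d_k-1}\prod_ju_{kj}$ for $U_k$, and $1$ for $T_i$.

\begin{proof}[Proof of Theorem~\ref{thB}$(1)$]
At $c=0$ we have $T_i^2=1$ and $U_k^{d_k}=a_k$. So translations in different coordinates commute. A fundamental parallelogram of $\Lambda_1$ contains $\ell/d_k$ points over the $k$th puncture. The commutator of its two sides is therefore $\prod_ka_k^{\ell/d_k}$ or its inverse. This product equals $q^{-1}$, since $\sum_k(\ell-\ell/d_k)=2\ell$ is even. Hence $\Lambda_Q=k\Lambda$ if $q$ has order $k$, and $\Lambda_Q=0$ if $q$ is not a root of unity. Apply Theorem~\ref{thA}.
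\end{proof}

\subsection{The character variety}
Now let $q=1$. Rescaling the $U_k$ by scalars with product $1$, we may assume that all $a_k=1$. The remaining parameters form a coset $P$ of a subtorus. It contains the point $o$ given by $u_{kj}=\exp(2\pi ij/d_k)$ and $t=1$, where the algebra is $\C G$.

The elements $U_m,T_1,\dots,T_{n-1}$ satisfy the relations of the Ariki--Koike algebra $\mathbf H_n$. We use the following facts from~\cite{AK}. Generically $\mathbf H_n$ is split semisimple, with simple modules indexed by $\ell$-multipartitions of $n$. Its central idempotents $e_\chi$ are rational on $P$ and regular at $o$. Restriction to $\mathbf H_{n-1}$ removes one box in all possible ways. The element
\[
X_m=T_{n-1}\cdots T_1U_mT_1\cdots T_{n-1}
\]
acts by $u_{mj}t^{2b}$ on the summand obtained by removing a box of content $b$ from component $j$. Let $e\in\mathbf H_n$ and $e'\in\mathbf H_{n-1}$ be the idempotents of the character $U_m\mapsto u_{m\ell}$, $T_i\mapsto t$.

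For $k<m$ put $X_k=T_{n-1}\cdots T_1U_kT_1^{-1}\cdots T_{n-1}^{-1}$. Place the first $n-1$ points in a small disc around the $m$th puncture. Then $X_1,\dots,X_m$ are the standard generators for loops of the last point that avoid this disc and the other punctures. They commute with $\mathbf H_{n-1}$, and $X_1\cdots X_m=1$.

Let $\cX_{u,t}$ be the variety of conjugacy classes of $m$-tuples of semisimple elements of $\mathrm{GL}_{n\ell}(\C)$ with product $1$ and with the following eigenvalues.
\begin{center}
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{l|l|c}
\hline
Matrix & Eigenvalue & Multiplicity\\
\hline
$X_k$, $k<m$ & $u_{kj}$, $1\le j\le d_k$ & $n\ell/d_k$\\
\hline
$X_m$ & $u_{mj}$, $1\le j<\ell$ & $n$\\
 & $u_{m\ell}t^{-2}$ & $n-1$\\
 & $u_{m\ell}t^{2n-2}$ & $1$\\
\hline
\end{tabular}
\end{center}
The map $\Phi$ of~\cite{EGO} sends a simple module $N$ to the tuple $(X_k|_{e'N})$.

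\begin{Lemma}\label{le:det}
Let $(u,t)\in P$ be generic. Form $m$ lists of equal size from the eigenvalues above, allowing any multiplicities, and suppose the product of all entries is $1$. If $u_{m\ell}t^{2n-2}$ occurs $\alpha$ times, then every multiplicity is $\alpha$ times the one in the table.
\end{Lemma}

\begin{proof}
A Laurent monomial that equals $1$ at a generic point is constant on $P$. So the exponent of $t$ is zero, and for each $k$ the exponent of $u_{kj}$ is independent of $j$. The first condition says that $u_{m\ell}t^{-2}$ occurs $(n-1)\alpha$ times. The second condition and the equality of sizes determine the remaining multiplicities.
\end{proof}

In particular no proper nonempty selection from the table, with equally many eigenvalues for each matrix, has product $1$. Under this condition a character variety with semisimple classes, if nonempty, is smooth of the expected dimension~\cite[Theorem~2.1.5]{HLR1} and connected~\cite[Theorem~1.1.1]{HLR2}. Here the dimensions of the conjugacy classes add up to $2(n\ell)^2+2n-2$. Subtracting $2\big((n\ell)^2-1\big)$ gives $\dim\cX_{u,t}=2n$.

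\subsection{Passing from the group algebra to generic parameters}

\begin{Proposition}\label{pr:generic}
For generic $(u,t)\in P$, the center $Z$ of $H=H_n(u,t)$ contains a polynomial algebra $S$ in $2n$ variables such that:
\begin{enumerate}\itemsep=0pt
\item[$(1)$] $H$ and each $e_\chi He$ are free $S$-modules of finite rank, and $\operatorname{rank}e_\chi He=\chi(1)^2\operatorname{rank}eHe$;
\item[$(2)$] the support of $H/HeH$ in $\Spec S$ has dimension at most $2n-2$;
\item[$(3)$] $eHe=Ze$;
\item[$(4)$] $eHe$ is generated by the elements $eXe$, where $X$ is a word in the $X_k^{\pm1}$.
\end{enumerate}
\end{Proposition}

\begin{proof}
\emph{A filtration.} Let $\nu$ be the norm on $\C$ whose unit ball is the convex hull of the units of $\Lambda_1$. Put $\|x\|_1=\sum_i\nu(x_i)$. Twice this norm is polyhedral. Choose $p$ very close to $0$, with $p_1,\dots,p_{n-1}$ much smaller than $p_n$. For integers $r\ge0$, let $\cF_r=F_{<r+1/2}$ with respect to $\|\cdot\|_1$.

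By Lemma~\ref{le:loops}, $\cF_r$ is a vector bundle on $P$. It has a basis of loops of length less than $r+1/4$, indexed by the elements $\lambda w$ with $\|\lambda\|_1\le r$. Hence $\cF_r\cF_{r'}\subseteq\cF_{r+r'}$. The generators of $\mathbf H_n$ are short loops, so the image of $\mathbf H_n$ lies in $\cF_0$.

For each orbit $O$ there is a central element in $\cF_{\|O\|_1}$, regular on $P$, that equals the orbit sum $z_O$ at $o$. To see this, apply Theorem~\ref{th:lift} to the norm $k\|\cdot\|_1+\|\cdot\|_0$, where $\|\cdot\|_0$ is strict polyhedral and $k$ is large and even. We denote this element by $\tilde z_O$.

Each assertion will follow from lower bounds on the ranks of countably many maps of vector bundles, defined on Zariski neighborhoods of $o$. Such bounds hold generically once they hold at $o$.

\emph{The algebra at $o$.} Here $\gr\C G=\bar L\rtimes W$, where $\bar L$ is the $n$th tensor power of the Stanley--Reisner ring of a square or a hexagon. This ring is reduced and Cohen--Macaulay of dimension $2n$. A nontrivial rotation preserves no vertex or edge of the polygon. So each $w\ne1$ has fixed locus of codimension at least two in $\Spec\bar L$.

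(1) Choose a homogeneous system of parameters $\bar f_1,\dots,\bar f_{2n}$ in $\bar L^W$, and lift it to combinations $f_i$ of the $\tilde z_O$ of the same degrees. Put $S=\C[f_1,\dots,f_{2n}]$. Over $\C[\bar f]$, the module $\bar L\rtimes W$ and its summands $e_\chi(\bar L\rtimes W)e\cong e_\chi\bar L$ are graded free. Their ranks are related as in (1), because $W$ acts generically freely on $\Spec\bar L$.

Lift homogeneous bases to sections $h_j$ of the corresponding bundles. The products $f^\alpha h_j$ of degree at most $r$ form a basis of $\cF_r$, respectively $e_\chi\cF_re$, at $o$. Hence they do so generically.

(2) The quotient $(\bar L\rtimes W)/(e)$ is supported on the locus where $W$ does not act freely. So at $o$,
\[
\dim\Big(\cF_r\Big/\sum_{i+j=r}\cF_i\,e\,\cF_j\Big)=O\big(r^{2n-2}\big).
\]
The same bound holds generically, and it bounds the growth of the $S$-module $H/HeH$.

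(3) The elements $\tilde z_Oe$ with $\|O\|_1\le r$ span $e\cF_re$ at $o$, hence generically.

(4) For a unit $\lambda$ of $\Lambda_1$, moving the last point along $[p_n,p_n+\lambda]$ gives a word in the $X_k^{\pm1}$ that lies in $\cF_1$. Every $\lambda\in\Lambda_1$ is a sum of $\nu(\lambda)$ units. So some word $X^\lambda\in\cF_{\nu(\lambda)}$ specializes at $o$ to translation by $\lambda$ in the last coordinate.

At $o$ identify $e\,\C G\,e$ with $\C[\Lambda]^W$. Then $eX^\lambda e$ is the $W$-average of that translation. Let $\mu\in\Lambda$ have $k$ nonzero coordinates $\mu_i$. The product of the corresponding elements $eX^{\mu_i}e$ is a positive multiple of $z_{W\mu}$, plus orbit sums $z_{W\mu'}$ in which $\mu'$ has fewer than $k$ nonzero coordinates and $\|\mu'\|_1\le\|\mu\|_1$. By induction on $k$, products of total degree at most $r$ span $e\cF_re$ at $o$. Hence they do so generically.
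\end{proof}

\subsection{The center and the simple modules}

\begin{proof}[Proof of Theorem~\ref{thB}$(2)$]
\emph{The isomorphism $Z\cong eHe$.} The map is onto by Proposition~\ref{pr:generic}(3). By part (2) of that proposition, some nonzero $f\in S$ lies in $HeH$. If $z\in Z$ and $ze=0$, then $zf=0$. Since $H$ is free over $S$, this forces $z=0$.

\emph{The morphism $\Phi$.} Let $\mathfrak n$ be a maximal ideal of $Z$ and put $N=He/\mathfrak nHe$. This module is finite-dimensional, and $\dim eN=1$. The $X_k$ act semisimply on $e'N$ with product $1$. By the branching rule their eigenvalues are among those in the table, and $eN$ is the eigenspace of $X_m$ for $u_{m\ell}t^{2n-2}$. Taking determinants and applying Lemma~\ref{le:det} with $\alpha=1$, we find exactly the multiplicities in the table.

The $Z$-module $E=e'He$ thus has all fibers of dimension $n\ell$. Since $Z$ is reduced by Proposition~\ref{pr:finite}, $E$ is projective. The operators $X_k$ on $E$ therefore define a morphism $\Phi\colon\Spec Z\to\cX_{u,t}$.

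\emph{$\Phi$ is an isomorphism.} On $E$ the idempotent $e$ is a spectral projection of $X_m$ of rank one, and so a fixed polynomial $\Pi(X_m)$. For a word $X$ we obtain
\[
eXe=\operatorname{tr}_E\big(\Pi(X_m)X\big)\,e .
\]
This trace is the pullback of a regular function on $\cX_{u,t}$. By Proposition~\ref{pr:generic}(4), $\Phi$ is a closed immersion. Its source is finite over $\Spec S$ and has dimension $2n$. Its target is smooth, connected, and of dimension $2n$. So $\Phi$ is an isomorphism.

\emph{The Azumaya property.} The modules $H$ and $He$ are free over $S$, so they are maximal Cohen--Macaulay over $Z$. As $Z$ is now known to be regular, they are projective. Consider the map of vector bundles $H\to\End_Z(He)$. By Morita theory it is an isomorphism wherever $HeH=H$. By Proposition~\ref{pr:generic}(2) this holds outside codimension two, so the map is an isomorphism everywhere.

The simple $H$-modules are therefore the fibers $N$ of $He$. By Proposition~\ref{pr:generic}(1), $\dim e_\chi N=\chi(1)^2$ for every $\chi$. So each $N$ restricts to the regular representation of $\mathbf H_n$.
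\end{proof}

\end{document}
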